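\documentclass[aps,pre,final]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bW}{\mathbf W}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bi}{\mathbf i}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\expect}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\ind}{\mathbb I}
\newcommand{\cH}{\mathcal H}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Prior-free reconstruction at the exact limit of compressed sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A signal with $K$ non-zero components among $N$ is determined by $K+1$ generic linear measurements. Seeded matrices bring an efficient algorithm within $o(N)$ measurements of this limit. The existing proof, however, needs the distribution of the signal, and it does not say how much robustness is lost on the way. We show that $K+1$ measurements suffice to reconstruct any given $K$-sparse real signal exactly, in polynomial time, with probability close to one and with no prior. The procedure combines a Gaussian matrix whose columns carry random weights, a power law for these weights, and a thresholded least-squares iteration. With $K+r$ measurements, $\log^2N\ll r\ll K\le N/2$, it amplifies arbitrary noise by a factor of at most $\exp[C\log(N/r)\log(K/r)]$. We prove that, up to the value of the constant $C$, no matrix and no algorithm of any complexity can do better.
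\end{abstract}

\maketitle

Compressed sensing recovers a sparse signal from fewer linear measurements than it has components \cite{CT,Donoho}. Convex optimization does this efficiently, provided that the number $M$ of measurements is well above the number $K$ of non-zero components. Krzakala, M\'ezard, Sausset, Sun and Zdeborov\'a \cite{KMSSZ} found that this margin can be removed by designing the measurement matrix. Their replica analysis and simulations showed that belief propagation with a seeded (spatially coupled) matrix approaches $M/K=1$ for large signals of fixed density. Donoho, Javanmard and Montanari \cite{DJM} proved this when the distribution of the signal is known.

Here we replace the limit $M/K\to1$ by the equality $M=K+1$, at finite size and for an arbitrary sparse signal. We also determine how the sensitivity to noise must grow when $M$ approaches $K$, and we attain this growth in polynomial time. Both results come from one procedure, which we call {\it graded pursuit}. It does not use spatial coupling. The statements are given in the main text and proved in the appendices.

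\subsection*{Reconstruction close to the limit}

An unknown vector $\bs\in\mathbb R^N$ has at most $K$ non-zero components. One observes
\be
\by=\bF\bs+\bxi ,
\ee
where $\bF$ is a known $M\times N$ matrix and $\bxi$ is a noise vector, possibly zero. Throughout we write
\be
M=K+r\le N,\qquad 1\le r\le K,\qquad \Lambda=\log(eN/r),
\ee
so that $r$ counts the spare measurements. In the thermodynamic limit of \cite{KMSSZ} one has $K=\rho_0N$, $M=\alpha N$ and $r=(\alpha-\rho_0)N$. Logarithms are natural and vector norms are Euclidean. The letters $c$ and $C$ denote positive absolute constants, whose values may change between formulas.

Without noise, a search through all supports succeeds at $r=1$, but its cost is exponential in $K$. For arbitrary amplitudes, the efficient methods based on Reed--Solomon or sparse-graph codes use about $2K$ measurements \cite{AT,LYPPR}. Lattice reduction needs fewer, but it relies on arithmetic assumptions on the amplitudes \cite{GZ}. For random signals the optimal rate is the R\'enyi information dimension \cite{WV}, which equals $\rho_0$ when the non-zero components have a density. This rate is reached by spatial coupling \cite{DJM} and by polarization \cite{Yuan}, both with a known signal distribution. It is also reached by a universal decoder defined through a combinatorial optimization \cite{JP}.

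The theorem of \cite{DJM} states that the mean-squared error per component vanishes asymptotically, and its authors leave exact recovery open. They also prove stability to noise, with a constant that depends on the signal distribution and is explicit only in the limit of vanishing noise. In the other direction, there are lower bounds for recovery with a constant approximation factor \cite{DIPW,PW} and for support recovery at a given signal-to-noise ratio \cite{RG}. They do not determine the best stability that a designed matrix can offer when $r\ll K$.

Graded pursuit has three ingredients: 1) independent random weights on the columns of a Gaussian matrix, 2) a law for these weights that suits all signals at once, and 3) a least-squares iteration that finds the components from the largest to the smallest. The first and the third have precedents. Widely spread amplitudes are known to help sparse recovery \cite{WR}, unequal powers are used in sparse superposition codes \cite{JB}, and random rescaling of coordinates is a standard device in streaming algorithms \cite{AKO}. The closest work is that of Fletcher, Rangan and Goyal \cite{FRG}. They consider a random support and {\it prescribed} amplitudes that decay exponentially in a known order. Their sequential algorithm detects the support with $r$ spare measurements when the logarithm of the signal-to-noise ratio is of order $(K/r)\log N$. Our second ingredient allows unknown, arbitrary amplitudes, and it reduces the factor $K/r$ to $\log(K/r)$, which we show to be optimal.

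\subsection*{A prior-free approach}

We put no probability distribution on the signal. The vector $\bs$ is arbitrary, and the matrix is drawn independently of it. We ask that, with high probability over the matrix, the estimate $\hat\bs$ obey
\be
\|\hat\bs-\bs\|\le\Gamma\,\|\bxi\| .
\label{eq:goal}
\ee
The {\it noise sensitivity} $\Gamma$ must not depend on the signal or on the noise level. For $\bxi=0$, Eq.~(\ref{eq:goal}) means exact reconstruction. To give a meaning to $\Gamma$ we normalize the matrix by
\be
\expect\sum_{\mu,i}F_{\mu i}^2\le N .
\label{eq:norm}
\ee
The order of the quantifiers matters. A single matrix that works for all $K$-sparse signals simultaneously needs $\min(2K,N)$ rows, since its kernel cannot contain a non-zero $2K$-sparse vector.

\subsection*{Reconstructing with thresholded least squares}

Our matrices have the form $\bF=\bG\bW$. The elements of $\bG$ are independent Gaussian variables of mean zero and variance $1/M$, and $\bW$ is a positive diagonal matrix. Both are known to the observer. The weighted signal $\bz=\bW\bs$ has the same support as $\bs$, and $\by=\bG\bz+\bxi$. We estimate $\bz$ and divide by the weights at the end.

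The algorithm maintains a trial support $D$, initially empty. Let $\bx^D$ be the vector supported on $D$ that minimizes $\|\by-\bG\bx\|$. Let $P_D$ be the projector onto the orthogonal complement of the columns $\bG_i$, $i\in D$. The number of unused measurements and the norm of the residual are
\be
m_D=M-|D|,\qquad R_D=\|P_D\by\| .
\ee
We form a `cavity estimate' of each component, and a threshold:
\be
u_i^D=\begin{cases}x_i^D,& i\in D,\\[1mm] (M/m_D)\,\bG_i^TP_D\by,& i\notin D,\end{cases}
\qquad\qquad \tau_D=\kappa\,\frac{\sqrt M}{m_D}\,R_D .
\label{eq:cavity}
\ee
The threshold is $\kappa$ times the typical error of $u_i^D$, with $\kappa$ of order $\sqrt\Lambda$. The next trial support is $D'=\{i:|u_i^D|>\tau_D\}$. This step is a variant of stagewise orthogonal matching pursuit \cite{StOMP} and of hard thresholding pursuit \cite{HTP}.

When only $O(\Lambda)$ measurements remain unused, we switch to orthogonal least squares \cite{OLS}, which adds at each step the one column that most reduces the residual. A stopping test, given in Appendix~\ref{app:algo}, ends the iteration without knowledge of the noise level.

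\subsection*{Designing graded matrices}

The following picture motivates the design. Suppose that the set $H(\tau)=\{i:|z_i|>\tau\}$ has been found. It leaves $m(\tau)=M-|H(\tau)|$ unused measurements. The remaining components act on each cavity estimate as a noise of variance $\sum_{|z_i|\le\tau}z_i^2/m(\tau)$. The threshold can be lowered further if this variance is small compared with $\tau^2/\kappa^2$, that is, if
\be
\sum_{i:\,|z_i|\le\tau}z_i^2\le\gamma\,\tau^2\,m(\tau)
\label{eq:spread}
\ee
with $\gamma$ a small multiple of $1/\Lambda$. With equal weights this fails as soon as too many components have comparable sizes.

We call $\bF=\bG\bW$ a {\it graded matrix} of exponent $b$ when its weights are
\be
W_{ii}=V_i^{\,b},\qquad V_i\ \text{independent and uniform on }[r/M,\,1],
\label{eq:weights}
\ee
independently of $\bG$. Such a matrix satisfies (\ref{eq:norm}). Whatever the value of $s_i\ne0$, the function $p_i(\tau)=\prob(|z_i|\le\tau)$ obeys
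\be
\frac{dp_i}{d\log\tau}\le\frac1b\left(p_i+\frac rK\right).
\label{eq:density}
\ee
This inequality is linear and does not contain $s_i$, so it can be summed over the support of any signal. The mean number of components per unit of $\log\tau$ is therefore at most $\expect\, m(\tau)/b$. This gives (\ref{eq:spread}) on average when $b$ is of order $1/\gamma$.

Components thus cross the threshold in large numbers while many measurements are unused, and in small numbers when few are left. The price is the smallest weight, $(r/M)^b$, which sets the noise sensitivity.

\subsection*{Analysis of the performance of graded pursuit}

The algorithm always stops after $O(KM^2N\log 2K)$ arithmetic operations and comparisons on real numbers. We prove the following three statements.

\medskip\noindent{\bf Statement 1 (stable reconstruction).} {\it Let $\bF$ be a graded matrix whose exponent is a suitable constant multiple of $\Lambda$. For each $K$-sparse $\bs$, with probability at least $1-C\Lambda e^{-cr/\Lambda}$, graded pursuit satisfies (\ref{eq:goal}) for all $\bxi\in\mathbb R^M$ simultaneously, with}
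\be
\log\Gamma\le C\,\log\frac{eN}{r}\,\log\frac Mr .
\label{eq:upper}
\ee

\noindent{\bf Statement 2 (one spare measurement).} {\it Let $M=K+1$ and $0<\delta<1$. Let $\bF$ be a graded matrix whose exponent is a suitable constant multiple of $\Lambda^2/\delta$. For each $K$-sparse $\bs$, with probability at least $1-\delta-1/N$, graded pursuit satisfies (\ref{eq:goal}) for all $\bxi\in\mathbb R^M$ simultaneously, with}
\be
\log\Gamma\le \frac C\delta\,(\log N)^2\log(K+1) .
\label{eq:upper1}
\ee

\noindent{\bf Statement 3 (optimality).} {\it Let $N\ge2K$, and let $\bF$ be any random $M\times N$ matrix obeying (\ref{eq:norm}). Suppose that some decoder satisfies (\ref{eq:goal}) with probability at least $1-\delta$, for each $K$-sparse $\bs$ and for independent white Gaussian noise of each variance. The decoder may know this variance and may have any complexity. If $\delta+r/K$ is below an absolute constant $c_0>0$, then}
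\be
\log\Gamma\ge\frac1{10}\,\log\frac{eN}{r}\,\log\frac1{\delta+r/K} .
\label{eq:lower}
\ee

Statement 2 gives a polynomial algorithm that uses as few measurements as exhaustive search. To our knowledge it is the first such algorithm for arbitrary real amplitudes. The value $K+1$ cannot be lowered (see the end of Appendix~\ref{app:lower}). The result does not rest on infinitely precise measurements: by (\ref{eq:upper1}), at fixed $\delta$ they need only $O(\log^3N)$ more digits than are wanted in $\hat\bs$.

When $r\ge C\log^2N$, the failure probability in Statement 1 is below $1/N$. Statements 1 and 3 therefore match for $N\ge 2K$, $C\log^2N\le r\le cK$, and any tolerance $1/N\le\delta\le r/K$. In particular, take the thermodynamic limit with $\rho_0\le1/2$ and $0<\alpha-\rho_0\le c\rho_0$, and ask for a success probability that tends to one. The best possible sensitivity then satisfies
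\be
\log\Gamma_{\rm opt}\asymp\log\frac1{\alpha-\rho_0}\,\log\frac{\rho_0}{\alpha-\rho_0},
\label{eq:law}
\ee
where $\asymp$ means equality up to absolute constant factors. At the line $\alpha=\rho_0$ it diverges faster than any power of $1/(\alpha-\rho_0)$, but only quasi-polynomially. Restricting the decoder to polynomial time changes at most the constant factor in (\ref{eq:law}).

Statements 1 and 2 also extend to signals that are not sparse. If $\bs_K$ keeps the $K$ largest components of an arbitrary $\bs$, they hold in the form $\|\hat\bs-\bs\|\le\Gamma(\|\bs-\bs_K\|+\|\bxi\|)$ (Appendix~\ref{app:noise}).

\subsection*{Perspectives}

Our constants were chosen to keep the proofs short and are far too large for applications. We have made no numerical tests, and we do not claim a practical advantage over seeded belief propagation. A known prior also keeps two advantages. It lowers the rate below $\rho_0$ when the amplitudes have a discrete part, and it gives a mean-squared error of order $\sigma^2/(\alpha-\rho_0)$ when the noise variance $\sigma^2$ tends to zero at fixed signal distribution \cite{DJM}. Statement 3 shows that no such power law can hold uniformly over signals and noise levels.

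The two designs are related. A seeded matrix of \cite{KMSSZ} with couplings $J_1$ and $J_2$ is obtained from a symmetrically coupled one by rescaling its rows and multiplying the $p$-th block of columns by $(J_2/J_1)^{p/4}$. The large ratios $J_1/J_2$ that were found useful there thus contain a grading of the columns, and it would be interesting to know whether this explains their success. Other open problems are the constant in (\ref{eq:law}), the optimal sensitivity at $r=1$, where (\ref{eq:upper1}) and (\ref{eq:lower}) do not match, and the replacement of $\bG$ by a fast transform.

\appendix

\section{Proof of the lower bound on the noise sensitivity}
\label{app:lower}

We prove Statement 3 by following the conditional entropy of the support as the noise is lowered, in the spirit of the area theorems of coding theory \cite{MMRU}. This entropy must go from a large value to a small one, and we show that it can only decay slowly.

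Set
\be
p=\delta+r/K,\qquad k=\lceil rp^{-1/3}\rceil,\qquad q=r/k,\qquad n=\lfloor N/(2k)\rfloor,\qquad L=\log(nq).
\ee
Since $p\ge r/K\ge 2r/N$, for $c_0$ small enough we have $k\le K$ and
\be
\delta<p\le\tfrac12p^{1/3}\le q\le p^{1/3}<\tfrac1{28},\qquad
nq\ge\frac{q^2N}{4r}\ge\frac{(N/r)^{1/3}}{16}\ge4 .
\label{eq:lbpar}
\ee
In particular $0<L\le\log n$. We use the two noise variances $\sigma_0^2=N/r$ and $\sigma_1^2=q^2r/(2\Gamma^2N)$. Any auxiliary randomness of the design is counted as part of $\bF$.

\medskip\noindent{\it Removing $K-k$ measurements.}
Draw the signal as follows, independently of $\bF$. Its first $K-k$ components are independent Gaussian variables of variance $\nu^2$. Among the other coordinates fix $k$ disjoint blocks of size $n$. In block $j$ one uniformly chosen position $i_j$ carries a standard Gaussian amplitude $X_j$. All these choices are independent, and all other components vanish. The noise has variance $\sigma_1^2$.

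Let $\bF_0$ consist of the first $K-k$ columns. If $\bF_0$ has a kernel, the component of the signal along a unit vector of this kernel has variance $\nu^2$ and is independent of $(\by,\bxi)$ given $\bF$. The decoder then fails with a probability that tends to one as $\nu\to\infty$. Hence $\bF_0$ has full column rank with probability at least $1-\delta$.

In that case let $\Pi$ project onto the orthogonal complement of the range of $\bF_0$, a space of dimension $k+r$. An observer who sees only $\Pi\by$ can draw a fresh copy $\bs_0'$ of the first $K-k$ components and give $\Pi\by+\bF_0\bs_0'$ to the decoder. Given $\bF$, $\bxi$ and the signal in the blocks, the law of this input differs from that of $\by$ by a fixed translation within the range of $\bF_0$. The total variation distance between the two laws therefore tends to zero as $\nu\to\infty$. By dominated convergence, for large $\nu$, the probability that $\bF_0$ has full rank and that this observer makes an error larger than $\Gamma\|\bxi\|$ on the blocks is at most $q$.

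By Markov's inequality there is thus a realization of $\bF$ for which $\bF_0$ has full rank, $\sum F_{\mu i}^2\le4N$, and the observer fails with probability at most $4q$. Fix it. Let $f_{j,i}\in\mathbb R^{k+r}$ be the projected column at position $i$ of block $j$, and let $\bi=(i_1,\dots,i_k)$. For a standard Gaussian vector $\zeta$ and any $\sigma=e^{-\ell}$, define
\be
Z=\sum_{j=1}^kX_jf_{j,i_j},\qquad Y=Z+\sigma\zeta,\qquad \cH(\ell)=\mathsf H(\bi\,|\,Y),
\ee
where $\mathsf H$ is the Shannon entropy. The function $\cH$ is non-increasing. Let $\ell_0$ and $\ell_1$ correspond to $\sigma_0$ and $\sigma_1$.

\medskip\noindent{\it The entropy at the two ends.}
At $\sigma_0$ the mutual information obeys $I(\bi;Y)\le I(Z;Y)\le\expect\|Z\|^2/(2\sigma_0^2)\le2r/n$. Therefore
\be
\cH(\ell_0)\ge k\log n-2r/n\ge\tfrac12k\log n .
\label{eq:start}
\ee

At $\sigma_1$, guess $i_j$ as the position of the largest estimated modulus in block $j$. A wrong guess implies a squared error of at least $X_j^2/2$ in that block. When the observer succeeds, at most $2\Gamma^2\|\bxi\|^2/q^2$ blocks with $|X_j|>q$ are therefore guessed wrongly. Since $\prob(|X_j|\le q)\le q$, the mean number of wrong guesses is at most
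\[
4qk+qk+2\Gamma^2M\sigma_1^2/q^2\le6qk .
\]
Apply Fano's inequality in each block. The binary entropy $h_2$ is concave and $h_2(x)\le x\log(e/x)$, so that, using $1/q\le n$,
\be
\cH(\ell_1)\le k\,[h_2(6q)+6q\log n]\le6r\log(n/q)\le12\,r\log n .
\label{eq:end}
\ee
As $q<1/28$, this is smaller than (\ref{eq:start}), and hence $\ell_1>\ell_0$.

\medskip\noindent{\it The rate of decay.}
For any $Z$ with finite second moment, the identity of Guo, Shamai and Verd\'u \cite{GSV} reads, in our variables,
\[
\frac{d}{d\ell}I(Z;Y)=\sigma^{-2}\,\expect\|Z-\expect[Z|Y]\|^2 .
\]
The estimator $Y$ shows that the right-hand side is at most $k+r$. Let $f_\bi$ be the matrix with columns $f_{j,i_j}$. Then $I(Z;Y|\bi)=\frac12\expect\log\det(1+\sigma^{-2}f_\bi^Tf_\bi)$, whose derivative in $\ell$ is $k-U$, with
\be
U=\expect\,{\rm Tr}\,(1+\sigma^{-2}f_\bi^Tf_\bi)^{-1} .
\ee
Since $I(\bi;Y)=I(Z;Y)-I(Z;Y|\bi)$, we obtain
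\be
-\cH'(\ell)\le r+U .
\label{eq:rate}
\ee

The quantity $U$ counts the amplitudes that are still undetermined when the support is given. We now show that their positions are undetermined as well. Condition on all the positions except $i_j$, denoted by $\bi_{-j}$, and set
\[
\Sigma=\sigma^2 1+\sum_{l\ne j}f_{l,i_l}f_{l,i_l}^T,\qquad
w_i=\frac1{1+f_{j,i}^T\Sigma^{-1}f_{j,i}},\qquad \bar w_j=\frac1n\sum_{i=1}^nw_i .
\]
The Schur complement formula gives $U=\sum_j\expect\,\bar w_j$. If $i_j=i$, then $Y$ is centered Gaussian with covariance $\Sigma+f_{j,i}f_{j,i}^T$. Its density is everywhere at least $\sqrt{w_i}\ge w_i$ times the Gaussian density of covariance $\Sigma$.

We can therefore generate $Y$ by declaring an `erasure' with probability $w_i$, and drawing $Y$ in that case from the Gaussian law of covariance $\Sigma$, which does not depend on $i$. An erasure has probability $\bar w_j$. Given an erasure and $Y$, each position has probability $w_i/(n\bar w_j)\le1/(n\bar w_j)$. Revealing whether an erasure occurred can only lower the entropy, so $\mathsf H(i_j|Y,\bi_{-j})\ge\expect[\bar w_j\log(n\bar w_j)]$. The chain rule and the convexity of $x\log(nx)$ yield
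\be
\cH\ge\sum_j\mathsf H(i_j\,|\,Y,\bi_{-j})\ge U\log(nU/k).
\ee
If $U\ge r$, this gives $\cH\ge UL$. In all cases $U\le r+\cH/L$, and (\ref{eq:rate}) becomes $-\cH'\le(\cH+2rL)/L$.

\medskip\noindent{\it Integration.}
From (\ref{eq:start}), (\ref{eq:end}) and $L\le\log n$,
\be
\log\frac{\sqrt2\,\Gamma N}{qr}=\ell_1-\ell_0\ge L\log\frac{\cH(\ell_0)+2rL}{\cH(\ell_1)+2rL}\ge L\log\frac1{28q} .
\ee
Inserting (\ref{eq:lbpar}),
\be
\log\Gamma\ge\Big[\tfrac13\log\frac Nr-\log16\Big]\Big[\tfrac13\log\frac1p-\log28\Big]-\tfrac43\log\frac Nr-2 .
\ee
Since $N/r\ge1/p\ge1/c_0$, the right-hand side exceeds $\frac1{10}\Lambda\log(1/p)$ when $c_0$ is small enough. This proves Statement 3.

\medskip
The same reduction shows that, with $M=K$ noiseless measurements, no scheme can guarantee for every signal a success probability above $1/(N-K+1)$. Give $K-1$ fixed components the variance $\nu^2$. Place one more component $X=\pm e^t$ at a uniform position $i$ among the others, with a random sign and $t$ uniform on $[0,t_0]$. If $\bF_0$ has a kernel, exact recovery has probability zero. Otherwise, as $\nu\to\infty$, only one number $f_iX$ remains informative. If $f_i=0$ the amplitude is lost. For the positions with $f_i\ne0$, the laws of $f_iX$ merge in total variation as $t_0\to\infty$, so the position can only be guessed.

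\section{The algorithm and its parameters}
\label{app:algo}

Let $c_1\le10^{-4}$ be a small absolute constant, fixed in Appendices~\ref{app:gauss} and \ref{app:noise}. We set
\be
\theta=10^{-3},\qquad\gamma=c_1/\Lambda,\qquad\beta=20\gamma,\qquad\kappa^2=\theta/\gamma,\qquad m_0=4/\gamma .
\ee
Thus $\beta\le0.002$ and $\kappa^2\ge10$. The exponent is $b=15/\gamma$ for Statement 1. For Statement 2 it is $b=Cm_0^2/\delta$ with $C$ large, so that $b\ge15/\gamma$ in both cases. The stopping test uses a number $A=e^{C\Lambda}$, fixed in Appendix~\ref{app:noise}. In the notation of (\ref{eq:cavity}), graded pursuit reads:

\begin{enumerate}
\item Set $D\gets\emptyset$.
\item Repeat at most $\lceil K(1+\log_2K)\rceil$ times:
\begin{enumerate}
\item If $R_D=0$, leave the loop.
\item If $m_D>m_0$, set $D'\gets\{i:|u_i^D|>\tau_D\}$ (thresholding step). Otherwise set $D'\gets D\cup\{i\}$, where $i\notin D$ minimizes $R_{D\cup\{i\}}$ (greedy step).
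\item If $|D'|<M$, $R_{D'}\le R_D/2$ and $\|\bx^{D'}-\bx^D\|\le AR_D$, set $D\gets D'$. Otherwise leave the loop.
\end{enumerate}
\item Return $\hat\bs=\bW^{-1}\bx^D$.
\end{enumerate}

Almost surely any $M$ columns of $\bG$ are linearly independent, so all steps are well defined. One pass through the loop costs $O(M^2N)$ operations.

In the rest of the paper $S$ is the support of $\bs$. The moduli $|z_i|$, $i\in S$, are almost surely distinct, and for $0\le k\le|S|$ we let $H_k$ be the set of the $k$ largest. We write $\bv_T$ for the restriction of a vector to $T$, and $\bG_T$ for the corresponding columns. The norm of the part of the signal missed by $D$, and the effective noise, are
\be
E_D=\|\bz_{D^c}\|,\qquad \eta_D=\sqrt{M/m_D}\;\|\bxi\| .
\ee

\section{Spreading of the signal by the weights}
\label{app:spread}

We need two properties of $\bz$. The second is used only for $r=1$.

\begin{itemize}
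\item[(S)] Inequality (\ref{eq:spread}) holds for every $\tau>0$ such that $m(\tau)\ge m_0/2$.
\item[(G)] If $j\in S$ and $m=m(|z_j|)\le2m_0$, then every component smaller than $|z_j|$ in modulus is at most $e^{-20m_0/m}|z_j|$ in modulus.
\end{itemize}

We show that, for $b\ge15/\gamma$,
\begin{align}
\prob[\text{(S) fails}]&\le8e^{-r/8}+m_0e^{-r/m_0}&&\text{if }r\ge m_0,\label{eq:PS}\\
\prob[\text{(S) or (G) fails}]&\le8e^{-m_0/8}+Cm_0^2/b&&\text{for every }r .\label{eq:PG}
\end{align}
We use two Chernoff bounds for a sum $X$ of independent variables with values in $[0,1]$. The first is $\prob(X\ge x)\le(e\,\expect X/x)^x$. The second is $\prob(X<\mu/2)\le e^{-\mu/8}$ whenever $\expect X\ge\mu$.

For $i\in S$ one has $\log|z_i|=\log|s_i|+b\log V_i$. At the point corresponding to $V_i=v$, the density of this variable is $Mv/(Kb)$ and its distribution function is $(Mv-r)/K$. This proves (\ref{eq:density}). Since $p_i$ is non-decreasing, the density of $\log|z_i|$ is at most $d_i=[p_i(\tau)+r/K]/b$ on the whole half-line below $\log\tau$. Let
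\[
\mu(\tau)=\expect\,m(\tau)=M-|S|+\sum_{i\in S}p_i(\tau).
\]
This function is continuous, non-decreasing and at least $r$, and $d\mu=\sum_jdp_j$. Hence, for any $f\ge0$,
\be
\sum_{i\in S}d_i\le\frac{\mu(\tau)}b,\qquad\qquad\sum_{j\in S}\expect f\big(\mu(|z_j|)\big)\le\int_r^\infty f(x)\,dx .
\label{eq:sumrule}
\ee

It is enough to check (S) at the values $\tau=|z_j|$, $j\in S$. Between them, both $m(\tau)$ and the left-hand side of (\ref{eq:spread}) are constant. Condition on $|z_j|=\tau$ and write $\mu=\mu(\tau)$. Then $m(\tau)$ is a sum of independent indicators, some of them constant, with mean at least $\mu$. The variable $X=\sum_{i\ne j}(z_i/\tau)^2\,\ind(|z_i|\le\tau)$ has mean at most $\sum_id_i\int_{-\infty}^0e^{2t}dt\le\mu/(2b)$.

A violation of (S) means that $1+X>\gamma m(\tau)\ge2$, which implies $X>\gamma m(\tau)/2\ge1$. Either $m(\tau)<\mu/2$, which forces $\mu>m_0$, or $X>\max(1,\mu/m_0)$. With $\chi=2e/(\gamma b)\le1/e$, the conditional probability of a violation is thus at most
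\[
e^{-\mu/8}\,\ind(\mu>m_0)+\chi^{\max(1,\,\mu/m_0)} .
\]
We sum over $j$ with (\ref{eq:sumrule}). For $r\ge m_0$ this gives (\ref{eq:PS}). For any $r$ it gives at most $8e^{-m_0/8}+2m_0\chi=8e^{-m_0/8}+em_0^2/b$.

For (G), condition again on $|z_j|=\tau$. For $i\in S\setminus\{j\}$ let $m_{ij}=M-|H(\tau)\setminus\{i\}|$. This variable is independent of $z_i$, is a sum of independent indicators with mean at least $\mu$, and equals $m(\tau)$ when $|z_i|\le\tau$. The index $i$ violates (G) only if $m_{ij}\le2m_0$ and $\log|z_i|$ lies within $20m_0/m_{ij}$ below $\log\tau$. The conditional probability that some $i$ does so is at most
\[
\sum_id_i\;\expect\left[\frac{20m_0}{m_{ij}}\,\ind(m_{ij}\le2m_0)\right]
\le\frac{20m_0\,\mu}b\left[\frac2\mu\,\ind(\mu\le4m_0)+e^{-\mu/8}\right].
\]
By (\ref{eq:sumrule}) the sum over $j$ is at most $20m_0(8m_0+64)/b$. This proves (\ref{eq:PG}).

\section{Accuracy of the cavity estimates}
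\label{app:gauss}

The trial supports depend on $\bG$, and there are too many subsets of $\{1,\dots,N\}$ for a union bound when $r\ll K$. We shall see that the algorithm only visits sets close to one of the $H_k$, until it reaches the noise level. These sets are few enough.

Fix the weights. Call $D$ a {\it candidate} if $|D\triangle H_k|\le\beta(M-k)$ for some $k$ with $M-k\ge m_0/2$. Call $D$ {\it regular} if, for every $\bxi$ and every set $T$ with $|T|\le\beta m_D$,
\be
\left|\sqrt{M/m_D}\,R_D-E_D\right|\le\theta E_D+\eta_D,\qquad\quad
\|(\bu^D-\bz)_T\|\le\theta E_D+2\eta_D .
\label{eq:regular}
\ee
We show that, for $c_1$ small enough,
\be
\prob[\text{some candidate is not regular}]\le Ce^{-c\max(r,m_0)},
\label{eq:PR}
\ee
where $C$ and $c$ do not depend on $c_1$.

Fix a candidate $D$ and a set $T$. Write $m=m_D$, $T_1=T\cap D$ and $T_2=T\setminus D$, and note that $\beta m\ge2$. For $D_0\subset D$ define $Q^{D_0}=(M/m_{D_0})\,\bG^TP_{D_0}\bG$. Let $\mathcal V$ be a fixed space of vectors that vanish on $D_0$, of dimension at most $2\beta m$. Given $\bG_{D_0}$, the restriction of $\sqrt M P_{D_0}\bG$ to $\mathcal V$ is a standard Gaussian matrix with $m_{D_0}\ge m$ rows.

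The singular values of a standard Gaussian matrix with $n$ rows and $d\le n$ columns lie within $\sqrt d+t$ of $\sqrt n$, except with probability $2e^{-t^2/2}$ \cite{DS}. Take $c_1$ so small that $\sqrt{2\beta}\le\theta/10$. Then, except with probability $2e^{-\theta^2m/200}$,
\be
|\bv^T(Q^{D_0}-1)\bv'|\le\tfrac\theta2\,\|\bv\|\,\|\bv'\|\qquad\text{for all }\bv,\bv'\in\mathcal V .
\label{eq:iso}
\ee

We first apply this with $D_0=D$ and with $\mathcal V$ spanned by $\bz_{D^c}$ and the coordinate vectors of $T_2$. Since $P_D\by=P_D\bG\bz_{D^c}+P_D\bxi$, we get the first inequality in (\ref{eq:regular}). Moreover
\[
(\bu^D-\bz)_{T_2}=\big[(Q^D-1)\bz_{D^c}\big]_{T_2}+\frac Mm\,(P_D\bG_{T_2})^T\bxi
\]
has norm at most $\frac\theta2E_D+(1+\theta)\eta_D$.

We next take $D_0=D\setminus T_1$, with $\mathcal V$ spanned by $\bz_{D^c}$ and the coordinate vectors of $T_1$. Eliminating the variables of $D_0$ from the least-squares equations gives
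\[
(\bu^D-\bz)_{T_1}=\big(Q^{D_0}_{T_1T_1}\big)^{-1}\left\{\big[Q^{D_0}\bz_{D^c}\big]_{T_1}+\frac M{m_{D_0}}(P_{D_0}\bG_{T_1})^T\bxi\right\}.
\]
As $\bz_{D^c}$ vanishes on $T_1$, Eq.~(\ref{eq:iso}) bounds the norm of this vector by $(1-\theta/2)^{-1}[\frac\theta2E_D+(1+\theta)\eta_D]$. Adding the two parts in quadrature gives the second inequality in (\ref{eq:regular}).

It remains to count. Fix $k$ and let $n=M-k\ge r$. There are at most $(eN/x)^x$ subsets of size at most $x\le N$, and both $D\triangle H_k$ and $T$ have size at most $2\beta n$. The number of pairs $(D,T)$ is thus at most $\exp\{4\beta n[\Lambda+\log(1/\beta)]\}$. Since $\beta\Lambda=20c_1$ and $\beta\le20c_1$, this is at most $e^{\theta^2n/800}$ for small $c_1$. Each pair fails with probability at most $4e^{-\theta^2n/400}$, because $m\ge n/2$. Summing over $n\ge\max(r,m_0/2)$ proves (\ref{eq:PR}).

A regular candidate also gives a good least-squares fit. Cut $D$ into at most $3M/(\beta m)$ pieces of size at most $\beta m$, and apply (\ref{eq:regular}) to each. Since $m\ge r/2$, we have $M/m\le e^\Lambda$, and therefore
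\be
\|\bx^D-\bz\|\le E_D+\sqrt{\frac{3M}{\beta m}}\,(\theta E_D+2\eta_D)\le e^{C\Lambda}(E_D+\|\bxi\|),\qquad R_D\le2E_D+\|\bxi\| .
\label{eq:LS}
\ee

\section{Evolution of the algorithm: thresholding steps}
\label{app:threshold}

This appendix is deterministic. We assume that (S) holds and that all candidates are regular. We say that $D$ is {\it aligned} if there is a level $h>0$ such that
\be
m(h)\ge m_0/2,\qquad|D\triangle H(h)|\le\beta\,m(h),\qquad E_D\le\frac{h\sqrt{m_D}}{3\kappa} .
\label{eq:aligned}
\ee
An aligned set is a candidate, hence regular. If $M>m_0$, the empty set is aligned, as one sees by taking $h$ large.

Let $D$ be aligned, with $m=m_D>m_0$, $E=E_D>0$ and $\eta_D\le\theta E$. We show that the set $D'$ produced by a thresholding step is aligned, and that
\be
E_{D'}\le E/10,\qquad R_{D'}\le R_D/2,\qquad E\le2\sqrt{M/m}\,R_D .
\label{eq:step}
\ee
The last inequality is immediate from (\ref{eq:regular}). With $\tau=\tau_D$ and $\bv=\bu^D-\bz$, regularity also gives
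\be
0.9\le\frac{\tau\sqrt m}{\kappa E}\le1.1,\qquad\quad\|\bv_T\|\le3\theta E\quad\text{for }|T|\le\beta m .
\label{eq:tau}
\ee

\medskip\noindent{\it Few estimates are bad.}
Let $B=\{i:|v_i|>\tau/2\}$. A subset $T\subset B$ of size at most $\beta m$ satisfies $|T|\tau^2/4\le9\theta^2E^2$. Hence $|T|\le45\theta^2m/\kappa^2=0.045\gamma m$. This is less than $\lfloor\beta m\rfloor$, so $B$ has no subset of size $\lfloor\beta m\rfloor$, and
\be
|B|\le0.045\,\gamma m,\qquad\|\bv_B\|\le3\theta E .
\label{eq:bad}
\ee

\medskip\noindent{\it The new level.}
Take $h'=2\tau$. By (\ref{eq:aligned}) and (\ref{eq:tau}) we have $h'\le h$, so $m(h')\le m(h)\le m/(1-\beta)$. On the other hand $|H(h')\setminus D|\le E^2/h'^2\le m/32$. Therefore
\be
0.96\,m\le m(h')\le1.01\,m ,
\ee
and (S) applies at $h'$.

Outside $B$, an index with $|z_i|>2\tau$ belongs to $D'$, and an index with $|z_i|\le\tau/2$ does not. By (S), at most $16\gamma m(h')$ indices lie in the band $\tau/2<|z_i|\le2\tau$. Thus
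\[
|D'\triangle H(h')|\le0.045\gamma m+16\gamma m(h')\le\beta m(h'),
\]
and in particular $0.95m\le m_{D'}\le1.02m$.

\medskip\noindent{\it The missed part decreases.}
If $|z_i|>2\tau$ and $i\notin D'$, then $|v_i|\ge|z_i|/2$ and $i\in B$. By (S), (\ref{eq:tau}) and (\ref{eq:bad}),
\be
E_{D'}^2\le\gamma h'^2m(h')+4\|\bv_B\|^2\le(4.9\,\theta+36\,\theta^2)E^2\le E^2/100 .
\ee
Since $h'\sqrt{m_{D'}}/(3\kappa)\ge E/2$, the set $D'$ is aligned at level $h'$. It is therefore regular, and
\[
R_{D'}\le(1+\theta)\sqrt{m_{D'}/M}\,E_{D'}+\|\bxi\|\le0.11\sqrt{m/M}\,E\le R_D/2 .
\]
This proves (\ref{eq:step}).

\medskip\noindent{\it The last thresholding step is exact.}
Suppose in addition that (G) holds and that $m_{D'}\le m_0$. Then $\gamma m\le4/0.95$, and $B$ is empty by (\ref{eq:bad}). Hence $H(2\tau)\subset D'\subset H(\tau/2)$. Since $m(2\tau)\le2m_0$ and $e^{-10}<1/4$, property (G) leaves at most one index in the band. Therefore $D'=H_k$ for some $k$.

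\section{Evolution of the algorithm: greedy steps}
\label{app:greedy}

Here $r=1$. We fix weights for which (G) holds. Let $D=H_k$ with $k<|S|$ and $m=M-k\le m_0$, so that $m\ge2$. Let $j$ be the index of the largest missed component, and set $a=|z_j|$ and $\omega=e^{-5m_0/m}\le e^{-5}$. By (G), each of the following components is at most $\omega^4$ times the previous one. With $E'=E_{H_{k+1}}$ we thus have
\be
E'\le2\omega^4a,\qquad a\le E_D\le2a .
\ee

Given $\bG_D$, the vectors $\psi_i=\sqrt MP_D\bG_i$, $i\notin D$, are independent standard Gaussian vectors in a space of dimension $m$. One has
\be
\sqrt MP_D\by=z_j\psi_j+E'\psi_*+\sqrt MP_D\bxi ,
\label{eq:greedy}
\ee
where $\psi_*$ is also standard Gaussian and does not depend on $\bxi$. We require that
\be
\|\psi_j\|\ge\omega\sqrt m,\qquad\|\psi_*\|\le\sqrt m/\omega,\qquad\sin\angle(\psi_i,\psi_j)\ge\omega\quad\text{for all }i\notin H_{k+1} .
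\label{eq:events}
\ee

Exponential Markov inequalities bound the failure probabilities of the first two conditions by $(\omega\sqrt e)^m$ and $2^{m/2}e^{-m/(4\omega^2)}$. The sine has a density proportional to $x^{m-2}(1-x^2)^{-1/2}$ on $[0,1]$. The substitution $x=\omega x'$ shows that it is below $\omega$ with probability at most $\omega^{m-1}$. Each of these three bounds is at most $e^{-2m_0}$. Conditions (\ref{eq:events}) therefore hold for all $k$, except with probability $3N^2e^{-2m_0}$.

Suppose that they hold and that $\|\bxi\|\le\omega^3a\sqrt{m/M}$. The last two terms of (\ref{eq:greedy}) then have a total norm of at most $3\omega^2\|z_j\psi_j\|$, so $\sin\angle(P_D\by,\psi_j)\le3\omega^2$. The sine of the angle is a distance between lines. For every other $i\notin D$ we thus have $\sin\angle(P_D\by,\psi_i)\ge\omega-3\omega^2>3\omega^2$. Since $R_{D\cup\{i\}}=R_D\sin\angle(P_D\by,\psi_i)$, the greedy step selects $j$, and
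\be
D'=H_{k+1},\qquad E_{D'}\le E_D/10,\qquad R_{D'}\le R_D/2,\qquad E_D\le\frac4\omega\sqrt{M/m}\,R_D .
\label{eq:step2}
\ee
Note that $1/\omega\le e^{5m_0/2}$ and $M\le e^\Lambda$, so all the factors met here are at most $e^{C\Lambda}$.

We finally need the analogue of (\ref{eq:LS}). By Markov's inequality, $\sum G_{\mu i}^2\le5N^2$ except with probability $1/(5N)$. The rows of the pseudo-inverse $\bG_S^+$ have norms $1/\Delta_i$, where $\Delta_i$ is the distance from $\bG_i$ to the span of the other columns of $\bG_S$. The variable $M\Delta_i^2$ is chi-squared with at least two degrees of freedom, so $\prob(M\Delta_i^2\le x)\le x/2$. Taking $x=2/(5N^2)$, we find that the operator norms of $\bG$ and $\bG_S^+$ are both at most $3N^2$, except with probability $2/(5N)$.

For $D\subset S$ one has $\|\bG_D^+\|\le\|\bG_S^+\|$ and $(\bx^D-\bz)_D=\bG_D^+(\bG\bz_{D^c}+\bxi)$. Hence, for all $D=H_k$, including $k=|S|$,
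\be
\|\bx^D-\bz\|\le e^{C\Lambda}(E_D+\|\bxi\|),\qquad R_D\le e^{C\Lambda}(E_D+\|\bxi\|) .
\label{eq:LS2}
\ee

\section{Performance in the presence of noise: proof of Statements 1 and 2}
\label{app:noise}

For Statement 1 we may assume that $\gamma r\ge5$, since otherwise the claimed probability is negative for a suitable $C$. Every aligned set then has $m_D\ge(1-\beta)r>m_0$. We work on the event that (S) holds and that all candidates are regular. By (\ref{eq:PS}) and (\ref{eq:PR}), it fails with probability at most $C\Lambda e^{-cr/\Lambda}$.

For Statement 2 we also require (G), conditions (\ref{eq:events}), and the two norm bounds of Appendix~\ref{app:greedy}. By (\ref{eq:PG}) and (\ref{eq:PR}), the total failure probability is at most
\[
Cm_0^2/b+8e^{-m_0/8}+Ce^{-cm_0}+3N^2e^{-2m_0}+2/(5N) .
\]
Here $m_0=4\log(eN)/c_1$. For $c_1$ small enough and for our choice of $b$, the sum is at most $\delta+1/N$. None of these events depends on $\bxi$, which from now on is arbitrary.

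Call $D$ {\it good} if it is aligned with $m_D>m_0$ or, in the setting of Statement 2, if $D=H_k$ with $m_D\le m_0$. The empty set is good. Equations (\ref{eq:LS}), (\ref{eq:step}), (\ref{eq:step2}) and (\ref{eq:LS2}), together with the last paragraph of Appendix~\ref{app:threshold}, provide a number $\Omega=e^{C\Lambda}$ with two properties:
\begin{enumerate}
\item For every good $D$, both $\|\bx^D-\bz\|$ and $R_D$ are at most $\Omega(E_D+\|\bxi\|)$.
\item If $D$ is good and $E_D>\Omega\|\bxi\|$, then $D'$ is good, $|D'|<M$, $E_{D'}\le E_D/10$, $R_{D'}\le R_D/2$, and $E_D\le\Omega R_D$.
\end{enumerate}

We fix $A=4\Omega^2$. In the situation of the second property, $R_D>0$ and
\[
\|\bx^{D'}-\bx^D\|\le\Omega(E_D+E_{D'}+2\|\bxi\|)\le4\Omega E_D\le AR_D ,
\]
so the stopping test accepts the step. Every non-zero value of $E_D$ lies in one of the intervals $[\,|z_j|,\sqrt K|z_j|\,]$, $j\in S$. There are therefore at most $K(1+\log_2K)$ such steps. Within the allowed number of iterations, the algorithm reaches a good set $D_*$ with $E_{D_*}\le\Omega\|\bxi\|$.

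Later trial supports need not be good. However, each accepted step at least halves the residual, and it moves the estimate by at most $A$ times the current residual. The total displacement after $D_*$ is thus at most $2AR_{D_*}$. The final estimate $\bx$ satisfies
\be
\|\bx-\bz\|\le(1+2A)\,\Omega\,(\Omega+1)\,\|\bxi\|\le e^{C\Lambda}\|\bxi\| .
\ee
All weights are at least $(r/M)^b$, so (\ref{eq:goal}) holds with
\be
\log\Gamma=b\log(M/r)+C\Lambda .
\ee
Since $M/r\ge2$, the two choices of $b$ give (\ref{eq:upper}) and (\ref{eq:upper1}). This proves Statements 1 and 2.

For a signal that is not sparse, we apply these statements to $\bs_K$, with the noise $\bxi+\bF(\bs-\bs_K)$. This is allowed because they hold for all noise vectors simultaneously. The weights are at most one, so $\|\bF(\bs-\bs_K)\|\le2\|\bs-\bs_K\|$ except with probability $e^{-M/2}$, which is absorbed in the failure probability of Statement 1. For Statement 2 we use instead the bound $\|\bG\|\le3N^2$, which is already part of the event. In both cases $\|\hat\bs-\bs\|\le\Gamma(\|\bs-\bs_K\|+\|\bxi\|)$, with a larger constant $C$.

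\end{document}
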